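\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\DD{\mathcal{D}}
\def\UU{\mathcal{U}}
\def\OO{\mathcal{O}}
\def\Int{\operatorname{int}}

\title[A nearby Lagrangian not homeomorphic to the zero section]{A nearby Lagrangian that is not homeomorphic to the zero section}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every closed $4$-manifold smoothly $s$-cobordant to $X$ embeds in $T^*X$ as an exact Lagrangian, with no restriction on the fundamental group. The proof turns the handles of the $s$-cobordism into double points of a Lagrangian immersion and cancels these by a Whitney trick along isotropic $3$-balls. Combining this with a recent counterexample to the Borel conjecture, we obtain a closed smooth $4$-manifold whose cotangent bundle contains a closed connected exact Lagrangian that is not homeomorphic to the zero section.
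\end{abstract}

\maketitle

\section{Introduction}

\subsection{The topology of nearby Lagrangians}

Let $X$ be a closed connected smooth manifold. A \emph{nearby Lagrangian} is a closed connected embedded exact Lagrangian submanifold $L\subset T^*X$. Arnold's nearby Lagrangian conjecture predicts that $L$ is Hamiltonian isotopic to the zero section. Much of the work on it has addressed a weaker question, which concerns only the manifold $L$: must it be diffeomorphic, or at least homeomorphic, to $X$?

There are strong constraints. Building on \cite{FSS,Nadler}, Abouzaid \cite{Ab1} and Kragh \cite{Kragh} proved that the projection $L\to X$ is a homotopy equivalence, and together they showed that it is a simple homotopy equivalence \cite{AK}. For homotopy spheres there are also restrictions on the smooth structure; see \cite{Ab2,AG}. In the other direction, the preprint \cite{O1} disproves Arnold's conjecture in $T^*(S^9\times S^{N-1})$ for some large $N$. The Lagrangian constructed there is diffeomorphic to the base, so it leaves the weaker question unanswered.

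\subsection{Main results}

We answer the question of homeomorphism in the negative.

\begin{theorem}\label{thm:main}
There are a closed connected smooth $4$-manifold $X$ and a nearby Lagrangian $L\subset T^*X$ such that $L$ is not homeomorphic to $X$.
\end{theorem}

The symplectic content of Theorem~\ref{thm:main} is a general existence result.

\begin{theorem}\label{thm:embed}
Let $W$ be a smooth $s$-cobordism between closed connected $4$-manifolds $X$ and $X'$. Then there is an exact Lagrangian embedding $X'\to T^*X$ whose projection to $X$ is homotopic to the homotopy equivalence determined by $W$.
\end{theorem}

By \cite{AK}, the statement would be false for an $h$-cobordism with nonzero torsion. It matters for Theorem~\ref{thm:main} that $\pi_1(X)$ is arbitrary: if this group is good in the sense of Freedman, then $X$ and $X'$ are homeomorphic \cite[Theorem~7.1A]{FQ}.

To deduce Theorem~\ref{thm:main} we need closed smooth $4$-manifolds that are smoothly $s$-cobordant and not homeomorphic. We construct them from the homotopy equivalent, nonhomeomorphic aspherical \emph{topological} $4$-manifolds of the preprint \cite{O2}. The input we use is stated as Theorem~\ref{thm:borel}. Theorem~\ref{thm:embed} does not depend on it.

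Here is the idea behind Theorem~\ref{thm:embed}. The handles of $W$ have index $2$ and $3$, so their cores embed in $T^*X$ as subcritical isotropic cells. Surgery on the zero section along these cells gives a Lagrangian immersion of $X'$ with one double point for each handle. To cancel the handles of $W$ one would need Whitney discs that avoid a union of $2$-spheres in a $4$-manifold, and such discs need not exist. To cancel the double points, it turns out that we only need discs that avoid a \emph{graph}, formed by the gradient lines between the critical points. These discs always exist.

\subsection{Relation to earlier constructions}

The immersion we start from is a version of the ambient surgery of Dimitroglou Rizell \cite{DR} and Bourgeois--Sabloff--Traynor \cite{BST}, whose Lagrangian form is Haug's antisurgery \cite{Haug}. We perform all the surgeries in a single chart, in order to keep track of the gradient lines between the handles.

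The elimination of Lagrangian intersections by Morse theory was studied by Eliashberg and Gromov \cite{EG}. Eliashberg and Murphy \cite{EMu} have a Whitney trick for Lagrangian double points that uses a loose Legendrian end, which is not available here. Casals, Pancholi and Presas \cite{CPP} use a ``Whitney bridge'' to remove intersections between a Legendrian and a contact submanifold of codimension two. We borrow the word for our isotropic $3$-balls.

Our passage to closed smooth examples uses the reflection trick of Davis \cite{Da1}. It was applied to exotic smooth structures in dimension four in \cite{DHHRS}.

\subsection{Outline of the paper}

Section~\ref{sec:handles} contains the smooth topology needed for Theorem~\ref{thm:embed}. We construct the immersion in Section~\ref{sec:immersion} and remove its double points in Section~\ref{sec:whitney}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:mainpf}.

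\section{Handles and Whitney Discs}\label{sec:handles}

In Sections~\ref{sec:handles}--\ref{sec:whitney} we fix $W$, $X$, $X'$ as in Theorem~\ref{thm:embed}. Corners are rounded when necessary. In this section we place the cores of all handles of $W$ in a hypersurface, and we find two systems of embedded Whitney discs in $X'$.

\subsection{A hypersurface containing the cores}

The steps of the proof of the $s$-cobordism theorem that precede the Whitney trick are valid in dimension five \cite[\S7.1]{FQ}. They give a handle decomposition of $W$ on $X$ with only $2$- and $3$-handles, with the following property. In the middle level $Z$, the belt spheres $S_i$ of the $2$-handles meet the attaching spheres $T_j$ of the $3$-handles transversely, with intersection numbers $\delta_{ij}\in\Z[\pi_1(Z)]$.

Thus we can set aside one point of each $S_i\cap T_i$ and divide the remaining intersection points into \emph{Whitney pairs}, which we index by $k$. In the universal cover of $Z$, each pair lifts to two intersection points of opposite sign between one lift of some $S_i$ and one lift of some $T_j$.

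Choose a cooriented embedded circle $\alpha_i\subset S_i$ through all the intersection points on $S_i$, along which the two points of each Whitney pair are consecutive. Let $a_k\subset\alpha_i$ be the arc between the points of the $k$th pair. Join these points also by an arc $b_k\subset T_j$. We take the $b_k$ to be embedded, disjoint, and disjoint from the other intersection points. The loop $a_k\cup b_k$ is null-homotopic in $Z$.

We may assume that the tubular neighborhoods $S_i\times D^2$ and $T_j\times D^2$ given by the handles form a standard plumbing. We may also assume that $\alpha_i$ is the equator of $S_i$ and crosses each plumbing disc along a diameter. Rotate the trivialization of $T_j\times D^2$ by a null-homotopic map $T_j\to SO(2)$, so that at every intersection point this diameter, with its coorientation, is the standard $D^1\subset D^2$. Then
\[
G=\bigcup_i(\alpha_i\times D^2)\ \cup\ \bigcup_j (T_j\times D^1)
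\]
is a compact cooriented hypersurface in $Z$. It is obtained from the $T_j\times D^1$ by attaching one $1$-handle for each of the arcs into which the intersection points divide the $\alpha_i$.

After lifting to the universal cover of $Z$, the intersection signs of $\alpha_i$ and $T_j$ in $G$ agree with those of $S_i$ and $T_j$ in $Z$. Hence $a_k$ leaves $T_j$ and returns to it on the same side in $G$.

\begin{proposition}\label{prop:V}
There is a compact cooriented hypersurface $V\subset W$, with boundary $\Sigma\sqcup\Sigma'$ where $\Sigma\subset X$ and $\Sigma'\subset X'$, such that:
\begin{enumerate}
\item $W$ is diffeomorphic to the result of gluing $V\times[-1,1]$ to $X\times[0,1]$ along a bicollar $\Sigma\times[-1,1]\subset X\times\{1\}$.
\item $V$ has a Morse function $f\colon (V;\Sigma,\Sigma')\to([-2,2];-2,2)$ and a gradient-like vector field $\xi$. The critical points have index $2$ and value $-\frac12$, or index $3$ and value $\frac12$. The level $f^{-1}(0)$ contains $G$. In this level, the ascending spheres of the critical points of index $2$ are the $\alpha_i$, and the descending spheres of those of index $3$ are the $T_j$.
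\end{enumerate}
\end{proposition}

\begin{proof}
Take a Morse function $W\to[-2,2]$ for the handle decomposition, with critical values $\pm\frac12$ and zero level $Z$, and a gradient-like field that is linear in the handles. Let $V_G$ be the closure of the union of the trajectories through $G$. Near each critical point it is a linear hyperplane containing the descending disc, namely $D^2\times D^2\subset D^2\times D^3$ or $D^3\times D^1\subset D^3\times D^2$. So $V_G$ is a cooriented hypersurface containing all descending manifolds.

Its intersection $R$ with $X$ is a compact cooriented hypersurface with boundary. Let $\Sigma\supset R$ be the boundary of a thin one-sided thickening of $R$ in $X$. The trajectories starting on $\Sigma\setminus R$ run to $X'$, and we let $V$ be their union with $V_G$. Restricting the function and the vector field gives (2).

Each handle of $W$ has the same core as the corresponding handle of $V$ and is the product of that handle with a normal interval. This gives (1).
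\end{proof}

From now on we identify $W$ with the model in (1). Thus $X'$ is obtained by cutting $X$ along $\Sigma$ and inserting $V\cup_{\Sigma'}V$. We write $e_\pm(v)=(v,\pm1)$ for the two embeddings of $\Int V$ in $X'$.

Outside $V_G$ the manifold $V$ is a product $(f^{-1}(0)\setminus G)\times[-2,2]$, on which $f$ is the last coordinate and $\xi$ is vertical. We set
\[
H=V_G\cap f^{-1}([-1,1]).
\]
This will be the set along which two sheets of our immersion coincide.

\subsection{The model for cancellation}

Push the loops $a_k\cup b_k$ out to disjoint embedded circles $\gamma_k\subset\partial G$. There is a choice here, since $\gamma_k$ may wind any number of times around the tube about $a_k$. We will fix it in Proposition~\ref{prop:discs}.

Let $G^*$ be the abstract $3$-manifold obtained from $G$ by attaching $2$-handles along the $\gamma_k$ and then adding a collar. Let $D_k\subset G^*$ be the core discs, so that $D_k\cap G=\partial D_k=\gamma_k$, and put $D=\bigcup_kD_k$. Define
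\[
U=V_G\ \cup\ \bigl((G^*\setminus\Int G)\times[-2,2]\bigr).
\]
Extend $f$ and $\xi$ from $V_G$ to $U$ as the last coordinate and a vertical field. Then $G^*$ is the zero level of $f$ on $U$. A collar of $\partial G$ identifies a neighborhood of $H$ in $U$ with a neighborhood of $H$ in $V$.

\begin{lemma}\label{lem:cancel}
Let $O$ be any neighborhood of $D$ in $U$. There are a vector field $\xi'$ and a function $h$ on $U$ such that $dh(\xi')>0$ everywhere, and $\xi'=\xi$ outside a compact subset of the interior of $H\cup O$.
\end{lemma}

\begin{proof}
The $D_k$ extend inside $G$ to disjoint embedded Whitney discs for the circles $\alpha_i$ and the spheres $T_j$ in the $3$-manifold $G^*$. Push each $a_k$ across its disc. This is an isotopy supported in the interior of the union of $G$ and an arbitrarily thin neighborhood of $D$. Afterwards $\alpha_i$ meets $T_j$ in exactly $\delta_{ij}$ points, namely those that were set aside. Realize the isotopy by changing $\xi$ in a thin slab about the zero level \cite[Lemma~4.7]{Milnor}.

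Now the critical points are paired by single transverse trajectories in $\Int H$, and there are no other trajectories between critical points. By \cite[Theorem~4.1]{Milnor} we can change the Morse function, keeping the vector field, so that different pairs occupy disjoint intervals of values. The cancellation theorem \cite[Theorem~5.4]{Milnor} alters the vector field in arbitrarily small neighborhoods of the connecting trajectories and makes it gradient-like for a function $h$ without critical points. The vertical boundary of $U$ causes no difficulty, since the flow is a product near it.
\end{proof}

\subsection{Embedded discs in $X'$}

\begin{lemma}\label{lem:H}
The manifold $H$ is a union of $0$-handles and $1$-handles. Among the $1$-handles there is one for each $k$ whose belt sphere meets $\gamma_k$ transversely in one point and misses the other $\gamma_l$.
\end{lemma}

\begin{proof}
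We obtain $H$ from a thickening $G\times I$ of its zero level by attaching $3$-handles along the $T_j$ on top and $2$-handles along the $\alpha_i$ at the bottom. The union of $T_j\times D^1\times I$ with its $3$-handle is a $4$-ball. Thus $H$ consists of these balls, a $1$-handle for each arc of the $\alpha_i$, and a $2$-handle for each $\alpha_i$.

Every $\alpha_i$ has an arc that is not one of the $a_k$, for instance one adjacent to the point that was set aside. Cancel the $2$-handle against the $1$-handle of this arc. The curves $\gamma_k$ avoid the cancelling handles and are unaffected. Finally, $\gamma_k$ runs once over the $1$-handle of $a_k$ and over no other $1$-handle.
\end{proof}

\begin{proposition}\label{prop:discs}
The curves $\gamma_k$ can be chosen so that the germs of $e_+$ and $e_-$ along $H$ extend to embeddings into $X'$ of a neighborhood of $H\cup D$ in $U$, with disjoint images, and so that each sphere
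\begin{equation}\label{eq:sphere}
e_+(D_k)\ \cup\ (\gamma_k\times[-1,1])\ \cup\ e_-(D_k)
\end{equation}
is null-homotopic in $W$.
\end{proposition}

\begin{proof}
Choose a null-homotopy of $a_k\cup b_k$ in $W$. It gives a disc $w_k$ in $W$ bounded by $\gamma_k\times\{0\}$. Let $\tau_k$ be a trivialization of $TU|_{\gamma_k}=TV|_{\gamma_k}$ that extends over $D_k$. Adding the normal vector of $V$ gives a trivialization of $TW|_{\gamma_k}$, and there is an obstruction $o_k\in\Z/2$ to extending it over $w_k$.

Up to a twist that is independent of all choices, $\tau_k$ is the frame formed by the tangent vector of $\gamma_k$, its normal in $\partial G$, the outward normal of $G$, and $\xi$. If $\gamma_k$ winds once more around $a_k$, the middle two vectors make one more full turn. This changes $\tau_k$ by the generator of $\pi_1(SO(4))$, and so it changes $o_k$. We choose $\gamma_k$ with $o_k=0$.

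Since $X'\subset W$ is a homotopy equivalence, $e_\pm(\gamma_k)$ bounds a disc $\Delta_k^\pm$ in $X'$ that is homotopic in $W$, relative to its boundary, to the union of $w_k$ with the annulus in $\gamma_k\times[-1,1]$ between levels $0$ and $\pm1$. By Lemma~\ref{lem:H}, the set $e_+(H)\cup e_-(H)$ is a regular neighborhood of a graph. By general position we may take the $\Delta_k^\pm$ to be generically immersed in its exterior, and to agree with $e_\pm(D_k)$ in a collar.

The normal bundle of $D_k$ in $U$ determines a framing of $\gamma_k$ in $\partial H$. The normal Euler number of $\Delta_k^\pm$ relative to this framing reduces modulo $2$ to $o_k$, because $TW|_{X'}=TX'\oplus\R$. It is therefore even, and we make it zero by adding local kinks.

We remove the double points by Norman's trick \cite{Norman}. Push the belt spheres of Lemma~\ref{lem:H} slightly out of $e_\pm(H)$. This provides each $\Delta_k^\pm$ with an embedded sphere that meets it once and misses all the other discs. These spheres are disjoint, have trivial normal bundles, and are null-homotopic in $X'$.

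At each double point of the union of the discs, choose one of the two sheets. Take an arc in the disc containing that sheet, from the double point to a new parallel copy of the sphere dual to that disc. The arcs can be taken disjoint. Tube the other sheet along the arc into the sphere. The resulting discs are embedded and disjoint, with the same Euler numbers and the same relative homotopy classes in $X'$.

As the Euler numbers vanish, these discs thicken to the required extensions of $e_\pm$. The sphere \eqref{eq:sphere} is homotopic to the double of $w_k$, so it is null-homotopic.
\end{proof}

\section{A Lagrangian Immersion}\label{sec:immersion}

In this section we immerse $X'$ in $T^*X$ so that the only self-intersection is the identification of $e_+(H)$ with $e_-(H)$.

\subsection{Extension over isotropic cells}

We use Gromov's $h$-principle for subcritical isotropic embeddings \cite{Gromov}, \cite[\S12.4]{EMi}, in the following relative form. Let $q$ be an embedding of a $d$-disc in a symplectic manifold of dimension greater than $2d$. Suppose that $q$ is isotropic near the boundary, and has zero symplectic area if $d=2$. Suppose also that $dq$ is homotopic through monomorphisms, relative to a neighborhood of the boundary, to an isotropic monomorphism $F$. Then there is an arbitrarily $C^0$-close isotropic embedding that equals $q$ near the boundary, and whose differential is homotopic to $F$ through isotropic monomorphisms, again relative to the boundary.

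A \emph{formal map} from a subset of a symplectic $8$-manifold $E$ to $T^*X$ will mean a continuous map covered by a fiberwise symplectic isomorphism from $TE$ to $T(T^*X)$.

\begin{lemma}\label{lem:extend}
Let $L\subset T^*X$ be an immersed closed $4$-manifold. Let $A\subset E$ be a compact subset of a finite union of submanifolds of dimension at most $4$. Let $\Delta\subset E$ be an embedded isotropic disc of dimension $d\in\{2,3\}$ that meets $A$ in a collar of $\partial\Delta$. Let $j$ be a symplectic embedding of a neighborhood of $A$ in $T^*X$ with $j(A\cap\Delta)\cap L=\emptyset$.

Suppose that $(j,dj)|_A$ extends to a formal map on $A\cup\Delta$, which has zero area on $\Delta$ if $d=2$. Then the germ of $j$ along $A$ extends to a symplectic embedding of a neighborhood of $A\cup\Delta$, in the given formal homotopy class, with $j(\Delta)\cap L=\emptyset$.
\end{lemma}

\begin{proof}
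We may assume that the formal map equals $(j,dj)$ on a slightly larger collar, which we keep fixed. Since $2d<8$ and $d+4<8$, we can perturb the underlying map of $\Delta$ to an embedding $q$ that misses $L$ and meets $j(A)$ only in $j(A\cap\Delta)$.

The formal map restricts to an isotropic monomorphism $F$ on $T\Delta$. The space of monomorphisms $\R^d\to\R^8$ is $(7-d)$-connected and $d\le 7-d$, so $dq$ and $F$ are homotopic relative to the collar. The $h$-principle replaces $q$ by an isotropic embedding. This has the same disjointness properties if it is close enough to $q$.

The homotopy of isotropic monomorphisms lifts to a homotopy of formal maps. We get a symplectic bundle isomorphism along $\Delta$ that extends the differential of the new embedding. The relative isotropic neighborhood theorem \cite{Weinstein} now extends $j$ to a local symplectomorphism near $A\cup\Delta$. It is injective on this compact set, and hence on a neighborhood of it.
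\end{proof}

\subsection{Surgery on the zero section}

We first flatten $f$ along $H$. Choose a smooth function $\rho\colon V\to[0,1]$ that is constant on trajectories and has zero set $V_G$. Choose a smooth $\beta\colon[-2,2]\to[-2,2]$ that vanishes on $[-1,1]$, has positive derivative elsewhere, and is the identity near $\pm2$. Put
\begin{equation}\label{eq:g}
g=(1-\rho)\,\beta(f)+\rho f .
\end{equation}
Then $g$ and $dg$ vanish on $H$, and $dg(\xi)>0$ outside $H$. Moreover $g=\rho f$ where $|f|\le1$, and $g=f$ near $\partial V$.

\begin{proposition}\label{prop:immersion}
There is a Lagrangian immersion $\iota\colon X'\to T^*X$ with the following properties.
\begin{enumerate}
\item Two distinct points have the same image if and only if they are $e_+(v)$ and $e_-(v)$ for some $v\in H$.
\item There are a constant $\kappa>0$ and a symplectic embedding $j$ into $T^*X$ of a neighborhood of $H$ in $T^*V$ such that, for $v$ near $H$,
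\[
\iota(e_-(v))=j(v,0),\qquad \iota(e_+(v))=j(v,\kappa\,dg_v).
\]
\item The map $\iota$ extends to a continuous map $W\to T^*X$ that is the zero section on $X$ and is constant on $\{v\}\times[-1,1]$ for every $v\in H$.
\end{enumerate}
\end{proposition}

\begin{proof}
Attach a collar $\Sigma\times(-3,-2]$ to $V$ to obtain $V^+$, and extend $g$ over it as the last coordinate. For a function $\phi$ on $V^+$ with regular value $0$, let
\[
\Lambda_\phi=\{(v,u)\in V^+\times\R : u^2=\phi(v)\}.
\]
We map $\Lambda_\phi$ to $T^*V^+$ by $(v,u)\mapsto(v,-u\,d\phi_v)$. This is the Lagrangian immersion with generating family $u^3/3-u\phi(v)$. Over $\{\phi>0\}$ it consists of the graphs of $\mp\,d(\frac23\phi^{3/2})$. Its double points lie over the critical points of $\phi$ in that region.

\smallskip
\emph{Step 1: a chart along $V$.} Let $\phi_0=-2-g$. This function is negative on $V\setminus\Sigma$, and $\Lambda_{\phi_0}$ is an embedded copy of $\Sigma\times(-1,1)$ that meets the zero section of $T^*V^+$ in $\Sigma$. Identify it with a bicollar of $\Sigma$ in $X$. The Lagrangian neighborhood theorem extends this identification to a symplectic embedding $j_0$ into $T^*X$ of a neighborhood of $\Sigma$ in $T^*V^+$, such that
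\begin{equation}\label{eq:preimage}
j_0^{-1}(X)=\Lambda_{\phi_0}\quad\text{on the domain of } j_0.
\end{equation}

We claim that $(j_0,dj_0)|_\Sigma$ extends to a formal map on $V$. Let $r\colon W\to X$ be a deformation retraction. There is an isomorphism $TW\cong r^*(TX\oplus\R)$ that is the obvious one along $X$. Restrict it to $V\subset W$ and complexify. This gives a stable isomorphism between $T(T^*V)|_V=TV\otimes\CC$ and $r^*T(T^*X)$.

Along $\Sigma$, both this isomorphism and the stabilization of $dj_0$ are, up to homotopy, the identity of $T\Sigma\otimes\CC$ plus a constant automorphism of the complementary $\CC^2$. They are therefore homotopic. The claim follows because the inclusion of $U(4)$ in the stable unitary group is $8$-connected.

Let $K\subset V$ be the union of the descending manifolds of $f$. Then $K\setminus\Sigma$ is a union of open isotropic cells of dimensions $2$ and $3$ in $T^*V^+$. Apply Lemma~\ref{lem:extend} with $L=X$ to a sufficiently large closed disc in each cell, taking the $2$-cells first. The area condition holds because each $2$-cell is mapped to a disc with boundary on the zero section, and its outer annulus is already isotropic. This extends $j_0$ to a neighborhood of $\Sigma\cup K$. After shrinking the neighborhood, \eqref{eq:preimage} still holds.

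A cut-off of the flow of $-\xi$ embeds $V$ in any given neighborhood of $\Sigma\cup K$, by a map that is the identity near $\Sigma$. Composing with its cotangent lift, we may assume that $j_0$ is defined and satisfies \eqref{eq:preimage} on a fiberwise convex neighborhood of all of $V$.

\smallskip
\emph{Step 2: the surgery.} For small $\delta>0$, choose a smooth function $\ell\colon(-3,2]\to[0,1)$ such that:
\begin{itemize}
\item $-1\le\ell'<0$ and $\ell(2)=0$;
\item $\ell(t)=-2-t$ exactly when $t\le-2-\delta$;
\item $\ell^{3/2}$ is affine near $0$.
\end{itemize}
Put $\phi_1=\ell(g)$. Then $\phi_1\ge\phi_0$, with equality where $g\le-2-\delta$. Where $g\ge-2-\delta$ we have $\phi_1\le\delta$ and $|d\phi_1|\le|dg|$. So over this region both $\Lambda_{\phi_0}$ and $\Lambda_{\phi_1}$ map to covectors of length $O(\sqrt\delta)$. These lie in the domain of $j_0$ when $\delta$ is small.

Remove from $X$ the image of this part of $\Lambda_{\phi_0}$ and insert the corresponding part of $\Lambda_{\phi_1}$. The trace of the replacement is the region $\{\phi_0\le u^2\le\phi_1\}$ over $\{g\ge-2-\delta\}$. This is a copy of $V\times[-1,1]$ attached along a bicollar of $\Sigma$. By Proposition~\ref{prop:V} we have obtained a Lagrangian immersion $\iota$ of $X'$. We make the identification so that $e_\pm(v)=(v,\pm\sqrt{\phi_1(v)})$ for $v$ near $H$.

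The critical set of $\phi_1$ is $H$, which together with \eqref{eq:preimage} gives (1). Near $H$ the function $\phi_1^{3/2}$ is a decreasing affine function of $g$. Composing $j_0$ with the fiberwise translation by $d(\frac23\phi_1^{3/2})$ therefore gives (2). For (3), collapse the collar $X\times[0,1]$ to $X$ and map the trace to $T^*V^+$ by interpolating linearly in $u$ in each cotangent fiber. Over $H$ this map takes only the value zero.
\end{proof}

\section{Removing the Double Points}\label{sec:whitney}

We now enlarge the chart of Proposition~\ref{prop:immersion}(2) so that it contains the Whitney discs in both sheets. In the larger chart, Lemma~\ref{lem:cancel} will separate the sheets.

\subsection{Bridges}

Extend $\rho$ from a neighborhood of $V_G$ to a smooth function $U\to[0,1]$ that is constant on trajectories and has zero set $V_G$. Define $g$ on $U$ by \eqref{eq:g}. Let $L_-\subset T^*U$ be the zero section and $L_+\subset T^*U$ the graph of $\kappa\,dg$. These meet exactly along $H$. The $k$th \emph{bridge} is
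\[
B_k=\{(v,\,t\kappa\,dg_v) : v\in D_k,\ 0\le t\le1\}\subset T^*U.
\]

Along $D_k$ we have $dg=\rho\,df$. This covector annihilates $TD_k$, and it vanishes exactly on $\partial D_k$. Hence $B_k$ is a topological $3$-ball, bounded by the copies of $D_k$ in $L_-$ and $L_+$. Its interior is a smooth open ball disjoint from $L_-\cup L_+$. It is isotropic, because it lies in the conormal bundle of $D_k$. Put $B=\bigcup_kB_k$, and let $e_\pm$ denote the extensions given by Proposition~\ref{prop:discs}.

\begin{proposition}\label{prop:bridge}
There is a symplectic embedding $j\colon\OO\to T^*X$ of an open neighborhood $\OO$ of $H\cup B$ in $T^*U$ such that
\[
j^{-1}(\iota(X'))=(L_-\cup L_+)\cap\OO,
\]
and such that $j$ sends the point of $L_\pm\cap\OO$ over $v$ to $\iota(e_\pm(v))$.
\end{proposition}

\begin{proof}
Near $H$ we use Proposition~\ref{prop:immersion}(2). Over a neighborhood of $H\cup D$, the maps $\iota\circ e_\pm$ are Lagrangian embeddings of $L_\pm$, whose images meet only along $H$. The relative Lagrangian neighborhood theorem, applied to each sheet, extends $j$ with the stated properties to a neighborhood of $H\cup\partial B$.

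The sphere $j(\partial B_k)$ is the image of the sphere \eqref{eq:sphere} under the map of Proposition~\ref{prop:immersion}(3). It is therefore null-homotopic in $T^*X$. Since $\pi_2(U(4))=0$, the pair $(j,dj)$ extends over $B_k$ as a formal map.

Apply Lemma~\ref{lem:extend} with $L=\iota(X')$ to a sufficiently large closed ball in the interior of each bridge in turn. The extended map sends the interiors of the bridges into the complement of $\iota(X')$. Any small enough neighborhood $\OO$ of $H\cup B$ now has the required properties.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:embed}}

We have no control over the size of $\OO$. The point of the following argument is that $L_+$ can be pushed along the bridges inside any neighborhood of them.

Near the zero level of $U$ we use coordinates $(y,f)$, where $y\in G^*$ is constant along $\xi$. In these coordinates $g=\rho(y)f$. Choose a cut-off function $\psi\colon G^*\to[0,1]$ that equals $1$ near $D$. For $\epsilon>0$ choose a compactly supported smooth $\sigma\colon\R\to\R$ with
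\[
\sigma(t)=t\ \text{ for } |t|\le1,\qquad -\epsilon\le\sigma'(t)<1\ \text{ for } |t|>1.
\]
For small $\eta>0$ define
\[
g_1=g-\rho(y)\,\psi(y)\,\eta\,\sigma(f/\eta).
\]
The correction is supported where $y\in\operatorname{supp}\psi$ and $f=O(\eta)$. On that region,
\begin{equation}\label{eq:dg1}
dg_1=\rho\,\bigl(1-\psi\,\sigma'(f/\eta)\bigr)\,df+O(\eta),
\end{equation}
and the error term has no $df$ component. The factor $1-\psi\sigma'$ lies in $[0,1+\epsilon]$. So we can first take $\operatorname{supp}\psi$ close to $D$ and $\epsilon$ small, and then take $\eta$ small, to ensure that the graphs of $\kappa\,dg$ and $\kappa\,dg_1$ over this region lie in $\OO$.

By \eqref{eq:dg1} we have $dg_1(\xi)\ge0$ on $U$, with equality exactly on the compact set
\[
H_1=H\cup\{\psi=1,\ |f|\le\eta\}.
\]
The function $g_1$ vanishes on $H_1$, and $H_1$ contains a neighborhood $O$ of $D$. Let $\xi'$ and $h$ be given by Lemma~\ref{lem:cancel} for this $O$. Wherever $\xi'\ne\xi$ we have $dg_1=0$. Hence $dg_1(\xi')\ge0$, again with equality exactly on $H_1$.

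Let $\chi$ be a cut-off function that equals $1$ near $H_1$ and is supported in a compact set over which the graphs of $\kappa\,dg$ and $\kappa\,dg_1$ lie in $\OO$. Put
\[
g_2=g_1+c\,\chi h,\qquad c>0.
\]
On an open neighborhood of $H_1$ where $\chi=1$, we have $dg_2(\xi')\ge c\,dh(\xi')>0$. On the complement of this neighborhood, $dg_1(\xi')$ has a positive lower bound. So for small $c$ the function $g_2$ has no critical points, and the graph of $\kappa\,dg_2$ over the support of $g_2-g$ lies in $\OO$.

Define $\iota'\colon X'\to T^*X$ by
\[
\iota'(e_+(v))=j(v,\kappa\,(dg_2)_v)\quad\text{for } v\in\operatorname{supp}(g_2-g),
\]
and by $\iota'=\iota$ elsewhere. This is a Lagrangian immersion homotopic to $\iota$. By Proposition~\ref{prop:bridge}, the part of it in $j(\OO)$ consists of the zero section and the graph of $\kappa\,dg_2$, which are disjoint. Outside $j(\OO)$ it agrees with $\iota$, which has no double points there. Thus $\iota'$ is an embedding.

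By Proposition~\ref{prop:immersion}(3), the projection $p\colon X'\to X$ of $\iota'$ is homotopic to the homotopy equivalence determined by $W$. The Liouville form pulls back under $\iota'$ to a closed $1$-form, which is therefore cohomologous to $p^*\theta$ for some closed $1$-form $\theta$ on $X$. Fiberwise translation by $-\theta$ makes $\iota'$ exact and does not change $p$. This proves Theorem~\ref{thm:embed}. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:mainpf}

By Theorem~\ref{thm:embed}, it remains to find two closed connected smooth $4$-manifolds that are smoothly $s$-cobordant and not homeomorphic. We smooth a topological example away from a point, close it up by reflections, and show that the resulting manifolds still distinguish the original ones.

\subsection{Reflections and the aspherical examples}

We recall the reflection trick \cite{Da1}, \cite[Chapter~11]{Da2}. Let $A$ be a compact connected topological $4$-manifold with nonempty connected boundary. Fix a flag triangulation of $\partial A$ with $n_0$ vertices. Gluing $2^{n_0}$ copies of $A$ along the cells dual to the vertices gives a closed connected manifold $\DD(A)$. We need two facts about it.

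\begin{itemize}
\item[(R1)] If we remove the interior of a slightly shrunken copy of $A$ from each of the $2^{n_0}$ copies, what remains is a PL $4$-manifold that depends only on the triangulated boundary. In particular, it is smoothable.
\item[(R2)] There is a noncompact regular cover $\UU(A)\to\DD(A)$ with an exhaustion by compact submanifolds $\UU_n(A)$. Here $\UU_1(A)=A$, and $\UU_{n+1}(A)$ is a boundary connected sum of $\UU_n(A)$ and a copy of $A$.
\end{itemize}

The first sentence of the following theorem is \cite[Theorem~1.1]{O2}. The second records how $M$ is constructed in \cite[Sections~3 and~4]{O2}. Our $C$ is the filling of the doubly covered chamber boundary there.

\begin{theorem}[\cite{O2}]\label{thm:borel}
There are closed connected aspherical topological $4$-manifolds $M$ and $N$, with the same word-hyperbolic fundamental group $\Pi$, that are not homeomorphic. The manifold $M$ is finitely covered by $\DD(C)$, where $C$ is a compact oriented $4$-manifold homotopy equivalent to a connected finite graph, $\partial C$ is connected, and $\pi_1(\partial C)\to\pi_1(C)$ is onto.
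\end{theorem}

We use the second sentence only through the next lemma.

\begin{lemma}\label{lem:S4}
Every compact subset of the universal cover $\widetilde M$ has a neighborhood that embeds in $S^4$.
\end{lemma}

\begin{proof}
The manifold $\widetilde M$ is the universal cover of $\UU(C)$, and the inclusions $\UU_n(C)\subset\UU(C)$ are $\pi_1$-injective. So a compact connected neighborhood of the given set lies in the universal cover of some $\UU_n(C)$. The fundamental group of $\UU_n(C)$ is free, hence residually finite. The neighborhood therefore embeds in a finite cover $C'$ of $\UU_n(C)$.

Like $C$, the manifold $C'$ is orientable and homotopy equivalent to a finite graph, and its boundary is connected and $\pi_1$-surjective. Attach $2$-handles to $C'$ along curves representing a free basis of $\pi_1(C')$. The result is contractible. Its double is a homotopy $4$-sphere, which is homeomorphic to $S^4$ by \cite{Freedman}.
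\end{proof}

\subsection{A smooth $s$-cobordism}

Homotopy equivalent closed aspherical topological $4$-manifolds with word-hyperbolic fundamental group are topologically $s$-cobordant \cite[Theorem~1.22 and Corollary~1.23]{Khan}. Fix an $s$-cobordism from $M$ to $N$. It has a topological handle decomposition with only $2$- and $3$-handles. In its middle level $Z$, we may assume that the belt spheres and the attaching spheres meet transversely, and that their tubular neighborhoods form a standard plumbing \cite[\S\S7.1, 9.1, 9.3, 9.5]{FQ}.

The plumbing has a smooth structure in which all the spheres are smooth, and its complement is connected. Choose a locally flat closed ball $\mathbb B$ in this complement and a point $z\in\Int\mathbb B$. A noncompact connected $4$-manifold is smoothable relative to its boundary \cite[\S8.2]{FQ}. So the smooth structure of the plumbing extends over $Z\setminus\{z\}$.

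Choose a compact connected smooth submanifold $A_Z\subset Z\setminus\{z\}$ of codimension zero whose interior contains $Z\setminus\Int\mathbb B$. Let $P$ be obtained from $A_Z\cap\mathbb B$ by capping off $\partial\mathbb B$ with a ball. Then $P$ is a compact connected submanifold of $S^4$ with locally flat boundary. By drilling smooth arcs out of $A_Z\cap\Int\mathbb B$, we arrange that $\partial P=\partial A_Z$ is connected and that $\pi_1(\partial P)\to\pi_1(P)$ is onto.

Attach smooth handles to the two sides of $A_Z\times[0,1]$ along the two families of spheres. This gives a smooth cobordism, trivial along the boundary, between compact smooth manifolds $A$ and $A'$. Topologically,
\[
A\cong P\# M,\qquad A'\cong P\# N.
\]
The cobordism is an $s$-cobordism, since its handles and their intersection matrix are those of the original one.

Fix a flag triangulation of $\partial P$, and set
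\[
X=\DD(A),\qquad X'=\DD(A'),\qquad Q=\DD(P).
\]
By (R1), the manifolds $X$ and $X'$ are closed and smooth. Inserting a copy of the cobordism for each copy of $A$ gives a smooth $s$-cobordism between them.

Topologically, $X$ is a connected sum of $Q$ and $m=2^{n_0}$ copies of $M$, and $X'$ is a connected sum of $Q$ and $m$ copies of $N$. The orientations used in these and later connected sums will play no role.

\subsection{Recovering the summands}

\begin{lemma}\label{lem:ends}
The group $\pi_1(Q)$ has one end.
\end{lemma}

\begin{proof}
The boundary of $\UU_n=\UU_n(P)$ is connected and $\pi_1$-surjective, so the pair $(\UU_n,\partial\UU_n)$ is $1$-connected. By duality,
\[
H_3(\widetilde{\UU}_n)\cong H^1(\UU_n,\partial\UU_n;\Z[\pi_1\UU_n])=0.
\]
Every compact subset of $\widetilde Q$ lies in a copy of some $\widetilde{\UU}_n$. Hence $H^1_c(\widetilde Q)\cong H_3(\widetilde Q)=0$. Since $\widetilde Q$ is noncompact, it has exactly one end.
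\end{proof}

\begin{proposition}\label{prop:nothomeo}
The manifolds $X$ and $X'$ are not homeomorphic.
\end{proposition}

\begin{proof}
Suppose that $F\colon X'\to X$ is a homeomorphism. Both fundamental groups are free products of $\pi_1(Q)$ and $m\ge2$ copies of $\Pi$. All of these factors have one end, so they are freely indecomposable and not cyclic. By the Kurosh subgroup theorem, $F_*$ induces a bijection between the conjugacy classes of factors.

Consequently there is a punctured summand $N^\circ\subset X'$, the complement of an open ball in a copy of $N$, whose fundamental group is carried onto a conjugate of that of a summand $M$ of $X$. We will use this to embed $N^\circ$ in $M$.

The groups of the summands $M$ lie in the normal subgroup $\pi_1(\UU(A))$. So $F|_{N^\circ}$ lifts to an embedding in $\UU_n(A)$ for large $n$. Now $\UU_n(A)$ is a connected sum of $\UU_n(P)$ and copies $M_1,\dots,M_n$ of $M$. The boundary connected sum $\UU_n(P)$ embeds in $S^4$, because $P$ does. We obtain an embedding
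\[
N^\circ\longrightarrow M_1\#\cdots\# M_n
\]
that maps $\pi_1(N^\circ)$ isomorphically onto a conjugate of one factor, say $\pi_1(M_1)$.

Lift this embedding to the cover corresponding to $\pi_1(M_1)$. That cover is a connected sum, in the pattern of a tree, of $M_1$ and copies of $\widetilde M$. The lifted image is compact, so it meets only finitely many of these copies, each in a compact set. Enlarge these sets to be connected and to contain the relevant connected sum balls. By Lemma~\ref{lem:S4}, we can then replace each of these copies of $\widetilde M$ by $S^4$. This gives an embedding $N^\circ\to M_1$. On fundamental groups it agrees with the lifted embedding followed by the collapse onto $M_1$, so it induces an isomorphism.

After shrinking $N^\circ$ along a collar, its boundary is a locally flat $3$-sphere in $M_1$. Hence $M\cong N\# Y$ for some closed $4$-manifold $Y$. By van Kampen's theorem $Y$ is simply connected. Since $M$ and $N$ are homotopy equivalent, $Y$ has Euler characteristic $2$. Thus $Y$ is a homotopy sphere, and $Y\cong S^4$ by \cite{Freedman}. So $M$ is homeomorphic to $N$, contradicting Theorem~\ref{thm:borel}.
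\end{proof}

Theorem~\ref{thm:embed} embeds $X'$ in $T^*X$ as an exact Lagrangian, and Proposition~\ref{prop:nothomeo} shows that it is not homeomorphic to the zero section. This proves Theorem~\ref{thm:main}. \qed

\begin{remark}
The roles of $X$ and $X'$ can be exchanged. By the Lagrangian neighborhood theorem and fiberwise scaling, every disc cotangent bundle of either manifold has an exact symplectic embedding in the cotangent bundle of the other. Our argument does not decide whether $T^*X$ and $T^*X'$ are symplectomorphic for this pair.
\end{remark}

\begin{thebibliography}{DHHRS24}

\bibitem[Abo12a]{Ab1} M.~Abouzaid, \emph{Nearby Lagrangians with vanishing Maslov class are homotopy equivalent}, Invent. Math. \textbf{189} (2012), 251--313.

\bibitem[Abo12b]{Ab2} M.~Abouzaid, \emph{Framed bordism and Lagrangian embeddings of exotic spheres}, Ann. of Math. \textbf{175} (2012), 71--185.

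\bibitem[AK18]{AK} M.~Abouzaid and T.~Kragh, \emph{Simple homotopy equivalence of nearby Lagrangians}, Acta Math. \textbf{220} (2018), 207--237.

\bibitem[AG26]{AG} D.~\'Alvarez-Gavela, \emph{Framed bordism of Lagrangian homotopy spheres via generating functions}, arXiv:2606.02409.

\bibitem[BST15]{BST} F.~Bourgeois, J.~Sabloff, and L.~Traynor, \emph{Lagrangian cobordisms via generating families: construction and geography}, Algebr. Geom. Topol. \textbf{15} (2015), 2439--2477.

\bibitem[CPP19]{CPP} R.~Casals, D.~Pancholi, and F.~Presas, \emph{The Legendrian Whitney trick}, arXiv:1908.04828.

\bibitem[Dav83]{Da1} M.~Davis, \emph{Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. \textbf{117} (1983), 293--324.

\bibitem[Dav08]{Da2} M.~Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[DHHRS24]{DHHRS} M.~Davis, K.~Hayden, J.~Huang, D.~Ruberman, and N.~Sunukjian, \emph{Exotic aspherical $4$-manifolds}, preprint, 2024.

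\bibitem[DR16]{DR} G.~Dimitroglou Rizell, \emph{Legendrian ambient surgery and Legendrian contact homology}, J. Symplectic Geom. \textbf{14} (2016), 811--901.

\bibitem[EG98]{EG} Y.~Eliashberg and M.~Gromov, \emph{Lagrangian intersection theory: finite-dimensional approach}, Amer. Math. Soc. Transl. Ser. 2 \textbf{186} (1998), 27--118.

\bibitem[EM02]{EMi} Y.~Eliashberg and N.~Mishachev, \emph{Introduction to the $h$-principle}, Graduate Studies in Mathematics 48, Amer. Math. Soc., 2002.

\bibitem[EM13]{EMu} Y.~Eliashberg and E.~Murphy, \emph{Lagrangian caps}, Geom. Funct. Anal. \textbf{23} (2013), 1483--1514.

\bibitem[Fre82]{Freedman} M.~Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem[FQ90]{FQ} M.~Freedman and F.~Quinn, \emph{Topology of $4$-manifolds}, Princeton University Press, 1990.

\bibitem[FSS08]{FSS} K.~Fukaya, P.~Seidel, and I.~Smith, \emph{Exact Lagrangian submanifolds in simply-connected cotangent bundles}, Invent. Math. \textbf{172} (2008), 1--27.

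\bibitem[Gro86]{Gromov} M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem[Hau15]{Haug} L.~Haug, \emph{Lagrangian antisurgery}, arXiv:1511.05052.

\bibitem[Kha12]{Khan} Q.~Khan, \emph{Homotopy invariance of $4$-manifold decompositions: connected sums}, Topology Appl. \textbf{159} (2012), 3432--3444.

\bibitem[Kra13]{Kragh} T.~Kragh, \emph{Parametrized ring-spectra and the nearby Lagrangian conjecture}, with an appendix by M.~Abouzaid, Geom. Topol. \textbf{17} (2013), 639--731.

\bibitem[Mil65]{Milnor} J.~Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton University Press, 1965.

\bibitem[Nad09]{Nadler} D.~Nadler, \emph{Microlocal branes are constructible sheaves}, Selecta Math. \textbf{15} (2009), 563--619.

\bibitem[Nor69]{Norman} R.~Norman, \emph{Dehn's lemma for certain $4$-manifolds}, Invent. Math. \textbf{7} (1969), 143--147.

\bibitem[Ope26a]{O1} OpenAI, \emph{A counterexample to the nearby Lagrangian conjecture}, preprint, 23 September 2026, \url{https://github.com/openai/math}.

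\bibitem[Ope26b]{O2} OpenAI, \emph{Nonhomeomorphic closed aspherical four-manifolds with the same homotopy type}, preprint, 4 October 2026, \url{https://github.com/openai/math}.

\bibitem[Wei77]{Weinstein} A.~Weinstein, \emph{Lectures on symplectic manifolds}, CBMS Regional Conference Series in Mathematics 29, Amer. Math. Soc., 1977.

\end{thebibliography}

\end{document}
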